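# Periodic monopoles and K-theoretic Coulomb branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a non-abelian Hodge theorem for singular monopoles on $\mathbf R^2\times S^1$ with any compact simple structure group. For generic parameters their moduli space is a hyperkähler orbifold. In one complex structure it parametrizes multiplicative Higgs bundles, and in another it is a torus quotient of a trigonometric slice in the affine Grassmannian. As a consequence, for every conformal or asymptotically free ADE quiver gauge theory with generic masses, the $K$-theoretic Coulomb branch is, away from its bubbling locus, a hyperkähler rotation of the Seiberg–Witten phase space.

## 1. Introduction

According to Seiberg and Witten [SW], an $\mathcal N=2$ gauge theory on $\mathbf R^3\times S^1$ has a hyperkähler moduli space of vacua. In one complex structure it is the phase space of the Seiberg–Witten integrable system. In another, its holomorphic functions are the expectation values of Wilson–'t Hooft operators [GMN]. These operators act by Hecke modifications [KW], and Braverman, Finkelberg, and Nakajima [BFN1, Remark 3.9] proposed to define their algebra as the equivariant $K$-theory of a space of such modifications. Its spectrum is the *$K$-theoretic Coulomb branch*. Physics thus predicts that this affine variety is a hyperkähler rotation of the Seiberg–Witten phase space. For some theories with gauge group a power of $\mathrm{SL}_2$ the variety has been related to a character variety [AS, AKS], where classical non-abelian Hodge theory applies.

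For ADE quiver theories, Cherkis and Kapustin [CK] and Nekrasov and Pestun [NP] argue that the space of vacua consists of *periodic monopoles*, that is, singular solutions of the Bogomolny equation on $\mathbf R^2\times S^1$. Foscolo [F] constructed their hyperkähler moduli spaces for $\mathrm{SO}(3)$. Scattering around $S^1$ turns a periodic monopole into a multiplicative Higgs bundle. This map has been studied by Charbonneau and Hurtubise [CH] and Smith [Sm] over closed surfaces, by Elliott and Pestun [EP] in the conformal case, and by Mochizuki [M1], who proved a Kobayashi–Hitchin correspondence on $\mathbf R^2\times S^1$ for $\mathrm U(n)$. On the other side, Finkelberg, Kuznetsov, and Rybnikov [FKR, §§1.2, 1.4] relate the Coulomb branch to trigonometric zastava spaces and slices, and regard these as spaces of periodic monopoles. To my knowledge, their identification with solutions of the Bogomolny equation has remained open.

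This article (a) constructs the hyperkähler moduli space of periodic monopoles for every compact simple group, and (b) identifies it with both holomorphic models. Sections 2 to 5 introduce the models, the Coulomb branch, the boundary conditions, and two scattering maps. The main results are Theorems 5.5 and 5.6, and they are proved in Sections 6 to 10.

The starting point is the correspondence of He and Walpuski [HW] over $[0,1]\times\Sigma$. Like them, we first parametrize the holomorphic data and then vary the Hermitian metric using [Si, D2]. Our second scattering map is modelled on the construction of rational maps from Euclidean monopoles [D1, H, J, BDG]. In contrast to those settings, $\mathbf R^2\times S^1$ has no boundary and no positive Green's function, so the maximum principle does not bound the metric. Following [M2] we exhaust by compact domains. We then show that a divergent sequence produces a reduction of finite energy, and that any such reduction forces a linear relation among the parameters.

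Three limitations should be stated. The parameters are generic in the explicit sense of Definition 2.2. The bubbling locus, which is empty in type A and for all unframed quivers, is not given a gauge-theoretic meaning. Finally, we neither prove completeness of the metric nor compare its holomorphic symplectic forms with the algebraically defined ones.

## 2. Trigonometric slices and multiplicative Higgs bundles

Let $K$ be a compact connected simple Lie group with trivial centre, and let $G\subset\mathrm{GL}(\mathfrak g)$ be its complexification. Let $T\subset G$ be the complexification of a maximal torus of $K$, and let $N_\pm$ be opposite maximal unipotent subgroups normalized by $T$. Denote the simple roots by $\alpha_1,\dots,\alpha_r$. For a cocharacter $\nu$ set $\ell(\nu)=\sum_{\alpha>0}\alpha(\nu)$. We write $u=u^{\mathfrak t}+u^\perp$ according to $\mathfrak g=\mathfrak t\oplus\mathfrak t^\perp$.

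Let $Y=\mathbf R^2\times\mathbf R/2\pi\mathbf Z$ have oriented Euclidean coordinates $(y,x,\theta)$. Set
$$z=y+ix,\qquad w=e^{x+i\theta},\qquad \rho=|z|.$$
The following are fixed throughout:

1. points $p_1,\dots,p_l\in Y$, $l\ge0$, and non-zero dominant cocharacters $\lambda_1,\dots,\lambda_l$;
2. points $c_1,\dots,c_r\in Y$ and positive integers $v_1,\dots,v_r$;
3. an element $q\in T$.

With $\mu=\sum_j\lambda_j-\sum_iv_i\alpha_i^\vee$, we require for every $i$ that
$$\alpha_i(\mu)\le0,\qquad\text{and}\qquad |\alpha_i(q)|<1\ \text{ if }\ \alpha_i(\mu)=0. \tag{2.1}$$
Set $z_j=z(p_j)$, $w_j=w(p_j)$, and
$$h_\infty=\prod_j(w-w_j)^{\lambda_j}\prod_i(w-w(c_i))^{-v_i\alpha_i^\vee},\qquad
g_\infty=q\prod_j(z-z_j)^{\lambda_j}\prod_i(z-z(c_i))^{-v_i\alpha_i^\vee}.$$

**Definition 2.2.** The parameters are *generic* if the numbers $x(p_j)$ are distinct and the following holds. Let $\chi$ generate the character group of a maximal parabolic subgroup containing $T$. Then there are no integers $b_j$ with $|b_j|\le2|\chi||\lambda_j|$ and
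$$\sum_jb_j=\sum_iv_i\chi(\alpha_i^\vee),\qquad \sum_jb_j\,x(p_j)=\sum_iv_i\chi(\alpha_i^\vee)\,x(c_i).$$

This excludes finitely many hyperplanes. *From now on the parameters are generic.*

A meromorphic $G$-valued function of $\zeta$ has *type* $\lambda$ at $a$ if it equals $k\,(\zeta-a)^\lambda k'$, with $k,k'$ holomorphic near $a$ and $\lambda$ dominant.

**Definition 2.3.** Let $\overline{\mathcal W}$ be the affine variety of rational maps
$$S=n_+hn_-,\qquad n_\pm\in N_\pm(\mathbf C(w)),\quad h\in T(\mathbf C(w)),$$
such that $S$ is regular on $\mathbf C\setminus\{w_j\}$, has type $\le\lambda_j$ at $w_j$, and $n_\pm=h/h_\infty=1$ at $w=\infty$. Let $\mathcal W$ be the open subset on which the types are exactly the $\lambda_j$. The *trigonometric slices* $\mathcal W^\times\subset\overline{\mathcal W}{}^\times$ are cut out by the further condition $h(0)=h_\infty(0)$. The torus $T$ acts by conjugation, and we set
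$$\mathcal M^{\rm Betti}=\mathcal W^\times/T .$$

The variety $\overline{\mathcal W}$ is a generalized slice in the sense of [BFN2, §2] and [BDG]. On it,
$$h=\prod_j(w-w_j)^{\lambda_j}\prod_iQ_i^{-\alpha_i^\vee}$$
for monic polynomials $Q_i$ of degree $v_i$. Every tuple $(Q_i)$ occurs in $\mathcal W$. To see this, multiply $\prod_j(w-w_j)^{\lambda_j}$ by the elements $\left(\begin{smallmatrix}0&-1\\1&Q_i\end{smallmatrix}\right)$ of the simple root subgroups, and normalize $n_\pm$ using $N_\pm(\mathbf C[w])$. In particular, $\mathcal M^{\rm Betti}\ne\varnothing$.

**Example 2.4.** If $K=\mathrm{SO}(3)$ and $l=0$, then $\mathcal M^{\rm Betti}$ is the space of rational functions of degree $v_1$ which vanish at $\infty$ and whose monic denominator satisfies $Q(0)=\pm w(c_1)^{v_1}$, up to scaling.

**Definition 2.5.** A *multiplicative Higgs bundle* is a $G$-bundle $\mathcal E$ on $\mathbf CP^1$ with a rational automorphism $g$, such that:

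1. $g$ is regular on $\mathbf C\setminus\{z_j\}$ and has type $\lambda_j$ at $z_j$;
2. in some trivialization near $\infty$, $g=g_\infty e^{b}$ with $b$ holomorphic, $\mathfrak t$-valued, and $O(z^{-2})$.

Denote the set of isomorphism classes by $\mathcal M^{\rm Dol}$.

By (2.1), $|\alpha(g)|<1$ near $\infty$ for every $\alpha>0$. Hence the trivialization in (2) is unique up to a $T$-valued function. In the ADE case, $\mathcal M^{\rm Dol}$ with the functions $\operatorname{tr}_Vg(z)$ is the Seiberg–Witten system of [NP]; see also [EP].

**Proposition 2.6.**

1. *Let $S\in\overline{\mathcal W}{}^\times$ and let $k_\pm\colon\mathbf C^*\to N_\pm$ be holomorphic. Then $k_+Sk_-$ does not take values in a proper parabolic subgroup containing $T$.*
2. *If $(\mathcal E,g)\in\mathcal M^{\rm Dol}$, then $g$ preserves no holomorphic reduction of $\mathcal E|_{\mathbf C}$ to a proper parabolic subgroup.*

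*Proof.* Suppose otherwise. We may assume that the parabolic subgroup $\Pi$ is maximal. Let $\chi$ generate its character group.

In case (1), the Gauss factors of an element of $\Pi$ lie in $\Pi$, so $\chi(k_+Sk_-)=\chi(h)$. In case (2), near $\infty$ the reduction is a fixed point of a regular element of $T$. It is therefore $T$-fixed, and we may assume $T\subset\Pi$.

The function $\chi(h)$, respectively $\chi(g)$, is rational. Its zeros and poles in $\mathbf C$ lie at the $w_j$, respectively the $z_j$, and have order at most $|\chi||\lambda_j|$. Hence $\chi(h/h_\infty)$, respectively $\chi(g)/\chi(g_\infty)$, is a constant multiple of
$$\prod_j(\zeta-\zeta(p_j))^{-b_j}\prod_i(\zeta-\zeta(c_i))^{v_i\chi(\alpha_i^\vee)},\qquad |b_j|\le2|\chi||\lambda_j|,$$
with $\zeta=w$, respectively $\zeta=z$. The first quotient equals $1$ at $0$ and at $\infty$. The second is $1+O(z^{-2})$. Since $\log|w|=\operatorname{Im}z=x$, both contradict Definition 2.2. ∎

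**Proposition 2.7.** *Set $d=2\sum_i(v_i-1)$. The variety $\mathcal W^\times$ is smooth of pure dimension $d+r$, and $T$ acts on $\overline{\mathcal W}{}^\times$ with finite stabilizers and closed orbits. Every multiplicative Higgs bundle has a finite automorphism group and a smooth Kuranishi space of dimension $d$.*

*Proof.* The stabilizers are finite by Proposition 2.6, so all orbits are closed.

For the smoothness of $\mathcal W$ we follow [MW]. A point over an Artinian local ring $B$ can be written as $k\prod_j(w-w_j)^{\lambda_j}k'$ with $k,k'\in G(B[w])$. Lift $k$ and $k'$ along a square-zero extension. The normalization at $\infty$ can be restored in exactly one way, by polynomial maps to $TN_+$ on the left and to $N_-$ on the right. Thus $\mathcal W$ is smooth, and
$$T_S\mathcal W=\frac{\mathfrak g[w]+\mathrm{Ad}_S\,\mathfrak g[w]}{(\mathfrak t+\mathfrak n_+)[w]+\mathrm{Ad}_S\,\mathfrak n_-[w]} .$$
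The determinant of $\mathrm{Ad}_S\colon\mathfrak n_-\to\mathfrak g/(\mathfrak t+\mathfrak n_+)$ is $\prod_{\alpha>0}\alpha(h)^{-1}$. Hence $\dim T_S\mathcal W=\sum_j\ell(\lambda_j)-\ell(\mu)=2\sum_iv_i$.

Suppose that $\tau\in\mathfrak t$ annihilates the derivative of $S\mapsto h(0)$ at a point of $\mathcal W^\times$. For the variation given by $a\in\mathfrak g[w]$, the function $\langle\tau,\delta\log h\rangle$ is the sum of the principal parts of $\langle\mathrm{Ad}_{n_+}\tau,a\rangle$. This vanishes at $0$ for every $a$. So $\mathrm{Ad}_{n_+}\tau$ has no poles, and equals $\tau$. Likewise $\mathrm{Ad}_{n_-}\tau=\tau$. Hence $\tau$ commutes with $S$, and $\tau=0$. This proves the assertion about $\mathcal W^\times$.

As in [HM, EP], the deformations of $(\mathcal E,g)$ are locally unobstructed and are governed by the complex
$$1-\mathrm{Ad}_g\colon\operatorname{ad}\mathcal E\to\mathcal T .$$
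Here $\mathcal T=\operatorname{ad}\mathcal E+\mathrm{Ad}_g\operatorname{ad}\mathcal E$, except that its $\mathfrak t$-component vanishes to second order at $\infty$. Since $dz$ has a double pole there, Serre duality identifies $(\mathbf H^2)^*$ with $\mathbf H^0$, the space of sections of $\operatorname{ad}\mathcal E$ fixed by $g$. Such a section is $\mathfrak t$-valued near $\infty$ and has constant characteristic polynomial. If it were non-zero, its eigenspaces would define a reduction contradicting Proposition 2.6. So $\mathbf H^0=\mathbf H^2=0$, and
$$\dim\mathbf H^1=\deg\mathcal T=\sum_j\ell(\lambda_j)-\ell(\mu)-2r=d.\qquad∎$$

We call Kuranishi families, and local slices for the action of $T$ on $\mathcal W^\times$, *charts*. A subset of $\mathcal M^{\rm Dol}$ or $\mathcal M^{\rm Betti}$ is open, and a function on it is holomorphic, if its pullback to every chart is.

## 3. K-theoretic Coulomb branches

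In this section $G$ is of type ADE, $v_i\ge2$, and $\lambda_j$ is the fundamental coweight of a node $i_j$. Orient the Dynkin diagram and set
$$\mathbf G=\prod_i\mathrm{GL}(v_i),\qquad \mathbf N=\bigoplus_{i\to i'}\operatorname{Hom}(\mathbf C^{v_i},\mathbf C^{v_{i'}})\oplus\bigoplus_j\operatorname{Hom}(\mathbf C,\mathbf C^{v_{i_j}}).$$
The torus $F=(\mathbf C^*)^l$ acts on the last summands. We have
$$-\alpha_i(\mu)=2v_i-\sum_{i'\sim i}v_{i'}-\#\{j:i_j=i\}.$$
Thus the first condition in (2.1) says exactly that the theory with gauge group $\prod_i\mathrm{SU}(v_i)$ and matter $\mathbf N$ is conformal or asymptotically free at every node.

Let $\mathcal R$ be the variety of triples of $(\mathbf G,\mathbf N)$ from [BFN1]. Consider the convolution algebras
$$\mathsf H=H_*^{\mathbf G_{\mathcal O}\times F}(\mathcal R),\qquad \mathsf K=K^{\mathbf G_{\mathcal O}\times F}(\mathcal R)\otimes\mathbf C .$$
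Both are graded by $\pi_1(\mathbf G)=\mathbf Z^r$. The degree zero part $\mathsf K_0$ is the flavour-equivariant algebra for $\prod_i\mathrm{SL}(v_i)$. The determinants and the characters of $F$ define a map $\operatorname{Spec}\mathsf K_0\to(\mathbf C^*)^{r}\times(\mathbf C^*)^l$ to the space of masses.

**Definition 3.1.** The *$K$-theoretic Coulomb branch* $\mathcal M_C$ is the fibre of this map over $\big((w(c_i)^{v_i})_i,(w_j)_j\big)$.

A massless version of the next result is indicated in [FKR, §1.4].

**Proposition 3.2.** *The variety $\mathcal M_C$ is irreducible and is isomorphic to a connected component of $\overline{\mathcal W}{}^\times/T$. The subset $\mathcal M_C^\circ=\mathcal M_C\cap\mathcal M^{\rm Betti}$ is Zariski open and dense. It equals $\mathcal M_C$ if every $\lambda_j$ is minuscule.*

*Proof.* By [BFN2, Theorems 3.10 and 3.20], the fibre of $\operatorname{Spec}\mathsf H$ over $(w_j)\in\operatorname{Lie}F$ is $\overline{\mathcal W}$. (We suppress a diagram automorphism in their conventions.) The equivariant parameters $w_{i,a}$ of $\mathbf G$ are the roots of $Q_i$, and the grading corresponds to the action of $T$.

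Use the same letters $w_{i,a},w_j$ for the equivariant parameters in $K$-theory. Localization embeds both $\mathsf H$ and $\mathsf K$ in $\mathbf C(w_{i,a},w_j)[u_{i,a}^{\pm1}]$. Both are generated by the dressed minuscule monopole operators; see [W] and [DK, §4]. These are the sums
$$\sum_{\sigma\in W_{\mathbf G}/W_\nu}\sigma\Big(f\,\frac{\prod_{\chi(\nu)<0}\mathsf e(\chi)^{-\chi(\nu)}}{\prod_{\beta(\nu)>0}\mathsf e(\beta)}\,u^\nu\Big);$$
see [BFN2, Proposition A.2]. Here $\nu$ is minuscule or zero, $\chi$ runs over the weights of $\mathbf N$, and $\beta$ runs over the roots of $\mathbf G$. The dressing $f$ is a $W_\nu$-invariant polynomial for $\mathsf H$, and a $W_\nu$-invariant Laurent polynomial for $\mathsf K$.

Each Euler class $\mathsf e$ has the form $w-w'$ in homology and $1-(w'/w)^{\pm1}$ in $K$-theory. The two fractions therefore differ by a $W_\nu$-invariant signed monomial, which can be absorbed into $f$. Hence $\mathsf K$ is obtained from $\mathsf H$ by inverting the $Q_i(0)$ and the $w_j$.

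It follows that $\mathcal M_C$ is the affine quotient of $\{S\in\overline{\mathcal W}:Q_i(0)=(-w(c_i))^{v_i}\}$ by $T$. This set is open and closed in $\overline{\mathcal W}{}^\times$, because $h(0)$ determines $(Q_i(0))_i$ up to finitely many choices.

The algebra $\mathsf H$ is free over the equivariant parameters, and is generically a torus fibration over them [BFN1]. So $\mathcal M_C$ is reduced and irreducible. At its generic point no $Q_i(w_j)$ vanishes, so $S$ has type exactly $\lambda_j$ at $w_j$. Finally, there is no dominant cocharacter strictly below a minuscule one. ∎

We call $\mathcal M_C\setminus\mathcal M_C^\circ$ the *bubbling locus*.

## 4. The Bogomolny equation over $\mathbf R^2\times S^1$

Set $\mathring Y=Y\setminus\{p_j\}$. A *configuration* $\mathbf A=(A,\xi)$ consists of a connection on a principal $K$-bundle $P\to\mathring Y$ and a section of $\operatorname{ad}P$. Set $\Phi=-i\xi$. The Bogomolny equation
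$$F_A=*d_A\xi$$
says that $\mathbf A$, regarded as a translation-invariant connection in dimension four, is anti-self-dual. Accordingly, we write
$$d_{\mathbf A}u=(\nabla_Au,[\xi,u]),\qquad L_{\mathbf A}=d_{\mathbf A}^*d_{\mathbf A},\qquad \mathscr D_{\mathbf A}=d_{\mathbf A}^*\oplus d_{\mathbf A}^+ .$$
The Laplacian $\Delta$ is the non-negative one.

**The singularities.** Let $r_j$ be the distance to $p_j$, and set $V=1/2r_j$. The Hopf map lifts a configuration near $p_j$ to a circle-invariant connection on a punctured ball in flat $\mathbf R^4$. This takes monopoles to instantons and divides $L_{\mathbf A}$ by $V$. It also preserves the quaternionic structure on variations and, up to a constant, their $L^2$ metric [K, P].

The configuration has a *Dirac type singularity* if the lift extends over the origin, with the circle acting on the central fibre through $\lambda_j$. Signs are chosen so that the Dirac monopole $\Phi=\lambda_j/2r_j$ is an example. Near $p_j$, all regularity statements and norms refer to the lift.

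**The end.** Let $\mathsf G$ be the harmonic function on $Y\setminus\{0\}$ which is asymptotic to $1/(2\operatorname{dist}(\cdot,0))$ at $0$ and equals $-\frac1{2\pi}\log\rho+O(e^{-\rho})$ at infinity. There is an abelian monopole $\mathbf A_\infty$, on a bundle $P_\infty$ with group $T\cap K$, whose Higgs field is
$$\Phi_\infty=-\tfrac1{2\pi}\log|q|+\sum_j\lambda_j\mathsf G(\cdot-p_j)-\sum_iv_i\alpha_i^\vee\,\mathsf G(\cdot-c_i).$$
After twisting by a flat connection, the monodromy of $\nabla_\theta+\Phi_\infty$ is $g_\infty$. By (2.1) there are $R,c>0$ such that
$$\alpha(\Phi_\infty)\ge c\quad\text{on }\{\rho\ge R\}\quad\text{for all }\alpha>0. \tag{4.1}$$
We enlarge $R$, and change the positive constants $c$ and $C$, whenever convenient.

Let $\mathcal C^k_\delta$ be the space of sections whose $C^{k,1/2}$ norm on unit balls is $O(\rho^{-\delta})$.

**Definition 4.2.** A configuration of class $C^{1,1/2}$ is *admissible* if it has Dirac type singularities and there is an isomorphism $P\cong P_\infty\times_{T\cap K}K$ over the end, called a *framing*, in which
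$$a=\mathbf A-\mathbf A_\infty\in\mathcal C^1_{3/2}\qquad\text{and}\qquad\mathscr D_{\mathbf A_\infty}a\in\mathcal C^0_{5/2}.$$
A *periodic monopole* is an admissible solution of the Bogomolny equation. Denote the set of isomorphism classes of periodic monopoles by $\mathcal M$.

For admissible $\mathbf A$ define the Banach spaces
$$\mathcal A=\{a\in\mathcal C^1_{3/2}:\mathscr D_{\mathbf A}a\in\mathcal C^0_{5/2}\},\qquad \mathcal U=\{u\text{ bounded}:d_{\mathbf A}u\in\mathcal A\}.$$
A product of two elements of $\mathcal A$ lies in $\mathcal C^1_3$. So these spaces depend only on the affine space $\mathbf A+\mathcal A$. By the Leibniz rule, the analogue of $\mathcal U$ for $\operatorname{End}(\operatorname{ad}P\otimes\mathbf C)$ is a Banach algebra. The unitary and the complex gauge transformations lying in it form Banach Lie groups $\mathcal G\subset\mathcal G^{\mathbf C}$. The group $\mathcal G$ has Lie algebra $\mathcal U$ and consists of all gauge transformations preserving $\mathbf A+\mathcal A$.

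**Proposition 4.3.** *Every element of $\mathcal G^{\mathbf C}$, and every change of framing, converges at infinity to an element of $T$.*

*Proof.* Such a $\gamma$ is bounded and satisfies $d_{\mathbf A_\infty}\gamma=O(\rho^{-3/2})$. By (4.1), $(\mathrm{Ad}_\gamma\tau)^\perp\to0$ for every $\tau\in\mathfrak t$. So $\gamma$ approaches the normalizer of $T$. It fixes $\Phi_\infty$ up to $o(1)$, so it approaches $T$. Its diagonal entries have gradient $O(\rho^{-3/2})$ and hence converge. ∎

**Mini-holomorphic structures.** Let $(t,\zeta)$ be either $(\theta,z)$, the *Dolbeault case*, or $(y,x+i\theta)$, the *Betti case*. Set
$$D=(\mathfrak d,\bar\partial)=(\nabla_t+\Phi,\,2\nabla_{\bar\zeta}),\qquad \mathfrak m(\mathbf A)=[\mathfrak d,\mathfrak d^*]+[\bar\partial,\bar\partial^*].$$
Call $\mathbf A$ *integrable* if $[\mathfrak d,\bar\partial]=0$. The Bogomolny equation holds if and only if $\mathbf A$ is integrable and $\mathfrak m(\mathbf A)=0$. On any associated bundle,
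$$D^*D=L_{\mathbf A}-\tfrac12\mathfrak m(\mathbf A). \tag{4.4}$$

The pair $D$ determines $\mathbf A$, and $\mathcal G^{\mathbf C}$ acts on $\mathbf A+\mathcal A$ by conjugating $D$. Multiplying variations of $D$ by $i$ defines a complex structure on $\mathcal A$. We call it $I$ in the Dolbeault case and $J$ in the Betti case. These two anticommute.

## 5. The scattering maps

Let $\mathbf A$ be admissible and integrable. An equivariant holomorphic bundle on a small ball in $\mathbf C^2$ is trivial. So near $p_j$ the structure $D$ is isomorphic to that of the Dirac monopole, and parallel transport by $\mathfrak d$ past $p_j$ has type $\lambda_j$; see [CH] and [HW, §5].

On the end write $\mathfrak d=\mathfrak d_\infty+a_0$. With $\Upsilon(X)=(e^X-1)/X$, we have
$$e^{-\eta}\,\mathfrak d\,e^{\eta}-\mathfrak d_\infty=\Upsilon(-\operatorname{ad}_\eta)\,\mathfrak d_\infty\eta+e^{-\operatorname{ad}_\eta}a_0 . \tag{5.1}$$
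We will make the right-hand side, or a component of it, vanish along each line $\zeta=\text{const}$. This is done by the contraction principle, with unknown $\mathfrak d_\infty\eta$, using a uniformly bounded right inverse of $\mathfrak d_\infty$. The right inverses commute with $\bar\partial_\infty$. Differentiating the equation therefore shows that $\bar\partial_\infty\eta$ obeys the same estimates as $\eta$.

**Proposition 5.2.** *In the Dolbeault case, the monodromy of $\mathfrak d$ defines an element of $\mathcal M^{\rm Dol}$. It is independent of the framing and invariant under $\mathcal G^{\mathbf C}$.*

*Proof.* On a slice $\theta=\text{const}$ missing the $p_j$ we obtain a holomorphic bundle $\mathcal E$ over $\mathbf C$, with monodromy $g$.

By (4.1), on each circle in the end $\mathfrak d_\infty$ is uniformly invertible on the complement of the constants $\mathfrak t$. Hence there is $\eta=O(\rho^{-3/2})$ for which (5.1) equals a function $b(z)\in\mathfrak t$ of the same size. Write $e^{-\eta}\bar\partial e^\eta=\bar\partial_\infty+\beta$. Integrability reads
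$$(\mathfrak d_\infty+\operatorname{ad}_b)\beta=\bar\partial_\infty b.$$
So $\beta$ is $\mathfrak t$-valued and independent of $\theta$, and $b$ is holomorphic. In particular $b=O(z^{-2})$.

Since $\beta=O(\rho^{-3/2})$, its Cauchy transform is $O(\rho^{-1/2})$, and we use it to gauge $\beta$ away. We obtain $\gamma\to1$ with
$$\gamma^{-1}D\gamma=(\mathfrak d_\infty+b,\ \bar\partial_\infty). \tag{5.3}$$
Fix once and for all a holomorphic $T$-frame $e^\infty$ of the model on the end of the slice. Extend $\mathcal E$ over $\infty$ by the frame $\gamma e^\infty$. In this frame $g=g_\infty e^{-2\pi b}$.

By Proposition 4.3, a change of framing or an element of $\mathcal G^{\mathbf C}$ alters this frame by a bounded holomorphic $T$-valued function. This does not change the extension. ∎

In the Betti case we first normalize the model. Choose $D_\infty$-parallel $T$-frames $e_\pm^\infty$ over $\{\pm y\ge R\}\cup\{|x|\ge R\}$. Write each as a unitary frame times $e^{f_\pm}$. Then $f_\pm$ is harmonic and $\partial_yf_\pm=-\Phi_\infty$.

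For $y>0$, the function
$$\tfrac1{2\pi}\operatorname{Re}(z\log z-z)+\int_y^\infty\big(\mathsf G+\tfrac1{2\pi}\log\rho\big)$$
is a harmonic $y$-primitive of $-\mathsf G$, and it is $O(1+|x|)$ for fixed $y$. There is a similar primitive for $y<0$. A harmonic function on $\mathbf C^*$ is a multiple of $x$ plus the real part of a holomorphic function. So we may choose the frames with $f_\pm(\pm R,\cdot)=O(1+|x|)$. Their transition function is then rational. After multiplying $e_+^\infty$ by a monomial,
$$e_-^\infty=e_+^\infty h_\infty,\qquad \pm\alpha(f_\pm)\le C(1+|x|)-c|y|\quad\text{for }\pm y\ge R,\ \alpha>0 .$$
We fix these frames.

**Proposition 5.4.** *In the Betti case, scattering from $y=-\infty$ to $y=+\infty$ defines an element of $\mathcal M^{\rm Betti}$. It is independent of the framing and invariant under $\mathcal G^{\mathbf C}$.*

*Proof.* On a ray $y\ge R$, invert $\mathfrak d_\infty$ by integrating the $\mathfrak n_+$-component from the left and the other components from $+\infty$. By (4.1), this maps $L^1$ boundedly to continuous functions vanishing at $+\infty$. Since $a_0$ is small in $L^1$, there is a $\mathfrak d$-parallel frame $e=e^\eta e_+^\infty$ with $\eta$ uniformly bounded and $\eta\to0$.

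For $k\in G$ we have $e^{f_+}ke^{-f_+}\to1$ if and only if $k\in N_+$. So the parallel frames asymptotic to $e_+^\infty$ form an $N_+$-bundle over $\mathbf C^*$. This bundle is holomorphic. Indeed, if $\bar\partial e=e\beta$, then $\beta$ is independent of $y$ and $\mathrm{Ad}(e^{f_+})\beta\to0$, so $\beta\in\mathfrak n_+$.

Choose a holomorphic section $e_+$. In the same way obtain an $N_-$-bundle at $y=-\infty$, with a holomorphic section $e_-$. Define $S$ by $e_-=e_+S$. It is holomorphic on $\mathbf C^*\setminus\{w_j\}$ and has type $\lambda_j$ at $w_j$.

For $|x|\ge R$ the construction can be carried out on the entire line. It yields a parallel frame $e_0=e^\eta e_+^\infty$ with
$$\sup|\eta|=O(|x|^{-1/2}),\qquad\eta(+\infty)=0,\qquad\eta(-\infty)\in\mathfrak t .$$
Set $h=e^{-\eta(-\infty)}h_\infty$. Then $e_0$ lies in the $N_+$-bundle and $e_0h$ lies in the $N_-$-bundle. Thus $S=n_+hn_-$, where $e_0=e_+n_+$.

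The Gauss factors are therefore meromorphic on $\mathbf C^*$ with finitely many poles, and $h/h_\infty\to1$ at $0$ and at $\infty$. Apply partial fractions along the central series of $N_\pm$. This gives unique choices of $e_\pm$ for which $n_\pm$ is rational, regular at $0$, and equal to $1$ at $\infty$. With these choices $S\in\mathcal W^\times$.

By Proposition 4.3, a change of framing or an element of $\mathcal G^{\mathbf C}$ conjugates $S$ by an element of $T$. ∎

We can now state the main results.

**Theorem 5.5.** *Assume (2.1) and that the parameters are generic.*

1. *With its $L^2$ metric, $\mathcal M$ is a non-empty hyperkähler orbifold of real dimension $4\sum_i(v_i-1)$.*
2. *Scattering around $S^1$ is a biholomorphism $(\mathcal M,I)\to\mathcal M^{\rm Dol}$.*
3. *Scattering in the direction $y$ is a biholomorphism $(\mathcal M,J)\to\mathcal M^{\rm Betti}$.*

Biholomorphisms refer to the underlying complex spaces. Together with Proposition 3.2 this gives the following.

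**Theorem 5.6.** *Consider a conformal or asymptotically free ADE quiver gauge theory with gauge group $\prod_i\mathrm{SU}(v_i)$, generic masses, and couplings $q$ satisfying (2.1). Then $\mathcal M_C^\circ$ is biholomorphic to a connected component of $(\mathcal M,J)$. In particular, it carries a hyperkähler orbifold metric whose rotation is a connected component of the Seiberg–Witten phase space $\mathcal M^{\rm Dol}$.*

*If the fundamental matter is attached only to minuscule nodes, this holds for the entire Coulomb branch $\mathcal M_C$. This includes all theories of type A and all unframed theories.*

In Sections 6 to 10 the two cases are treated together. *Holomorphic data* means a multiplicative Higgs bundle or a point of $\mathcal W^\times$.

## 6. Parametrizing holomorphic data

**Definition 6.1.** A *reference configuration* is a smooth, admissible, integrable configuration such that:

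1. near each $p_j$ it is the Dirac monopole;
2. on the end it differs from an abelian monopole $\mathbf A_\infty+a_{\rm ab}$ by $O(e^{-c\rho})$, where $a_{\rm ab}=O(\rho^{-2})$, and both estimates hold with all derivatives.

**Proposition 6.2.** *All holomorphic data arise from reference configurations. A holomorphic family of data over a manifold locally arises from a holomorphic map $u\mapsto\mathbf A_u\in\mathbf A+\mathcal A$ with integrable values.*

*Proof.* The data define a mini-holomorphic $G$-bundle $E$ over $\mathring Y$. In the Betti case, glue two trivial bundles with frames $e_\pm$ by $e_-=e_+S$. In the Dolbeault case, modify $\mathcal E$ at each $p_j$ as prescribed by $g$, and close up using $g$.

The type condition identifies $E$ near $p_j$ with the Dirac model. Since $G/K$ is contractible, it remains only to choose an identification with the model over the end. In the Dolbeault case the trivialization at $\infty$ provides one, with $D$ of the form (5.3). This is an abelian monopole, and $\mathscr D_{\mathbf A_\infty}a_{\rm ab}=0$.

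In the Betti case, for $|x|$ large write $e_0=e_+n_+$ and $h=e^bh_\infty$, with $b=O(e^{-|x|})$. Fix a large constant $M$. For $\pm y\ge2M|x|$, send $e_\pm^\infty$ to $e_\pm$. In between, send $e_+^\infty$ to $e_0k$, where
$$k=\begin{cases}\exp(-\chi_1\log n_+)&\text{if } M|x|\le y\le2M|x|,\\ \exp(\chi_2b)&\text{if } |y|\le M|x|,\\ h\exp(\chi_3\log n_-)h_\infty^{-1}&\text{if }-2M|x|\le y\le-M|x|.\end{cases}$$
The $\chi_i$ are cut-off functions of $y/|x|$, chosen so that the definitions agree near the interfaces.

In the middle sector, $D-D_\infty$ is exponentially small because $b$ is. In the other two sectors it is $\mathrm{Ad}(e^{f_\pm})$ applied to a bounded $\mathfrak n_\pm$-valued expression. This is exponentially small if $M$ is large. The resulting configuration has scattering matrix $S$.

In a family, the identifications near the $p_j$ and on the end can be chosen holomorphic in $u$. So can local mini-holomorphic trivializations on the remaining compact set. Patching the resulting local isomorphisms $E_0\to E_u$, with a partition of unity and the exponential map, gives global smooth isomorphisms depending holomorphically on $u$. Pulling back $D_u$ gives the required map. ∎

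## 7. Uniqueness

**Proposition 7.1.** *Both scattering maps are injective on $\mathcal M$.*

*Proof.* An isomorphism between the holomorphic data of two monopoles extends by parallel transport to an isomorphism $\Psi$ of mini-holomorphic bundles over $\mathring Y$. We claim that $\Psi$ is bounded.

Near $p_j$ this follows from Hartogs' theorem on the lift. In the Dolbeault case, on the end $\Psi=\gamma'k\gamma^{-1}$, with $\gamma,\gamma'$ as in (5.3) and $k$ a $T$-valued function holomorphic at $\infty$.

In the Betti case $\Psi e_\pm=e'_\pm t_0$ for some $t_0\in T$. For $|x|\ge R$ it follows that $\Psi e_0=e_0't_0$, so $\Psi=e^{\eta'}t_0e^{-\eta}$ is bounded. For $|x|\le R$ and $\pm y\ge R$ we have
$$\Psi=e^{\eta'}e^{f_\pm}k(w)e^{-f_\pm}e^{-\eta},$$
with $k$ a continuous map to $TN_\pm$. This is bounded as well.

By (4.4), $\Delta|\Psi|^2=-2|d\Psi|^2$, where $d$ is induced by the two monopoles. By Proposition A.1, $|\Psi|$ is constant, so $d\Psi=0$. The unitary factor in the polar decomposition of $\Psi$ is then an isomorphism of monopoles. ∎

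## 8. Construction of the Hermitian metric

Let $\mathbf A$ be a reference configuration from Proposition 6.2. For a section $s$ of $i\operatorname{ad}P$ we have $|Ds|=|d_{\mathbf A}s|$ and
$$\langle\mathfrak m(e^{s/2}\mathbf A)-\mathfrak m(\mathbf A),s\rangle=\tfrac12\Delta|s|^2+\langle\Upsilon(\operatorname{ad}_s)Ds,Ds\rangle; \tag{8.1}$$
see [Si] and [HW, §11.2]. The last term is at least $\big|d|s|\big|^2$. So if $e^{s/2}\mathbf A$ is a monopole, then $\Delta|s|\le|\mathfrak m(\mathbf A)|$ weakly.

**Proposition 8.2.** *There is a bounded smooth $s$ on $\mathring Y$ with $d_{\mathbf A}s\in L^2$ and $\mathfrak m(e^{s/2}\mathbf A)=0$.*

A section $u$ of $i\operatorname{ad}P$ with values in a single non-zero adjoint orbit of $K$ defines a reduction to a proper parabolic subgroup $\Pi$. Its Lie algebra is the sum of the non-positive eigenspaces of $\operatorname{ad}_u$, and the orbit is identified with $G/\Pi$. The following result takes the place of a stability condition.

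**Proposition 8.3.** *No such reduction is preserved by $D$ and satisfies $d_{\mathbf A}u\in L^2$.*

*Proof.* In the Dolbeault case this follows from Proposition 2.6(2).

In the Betti case, the reduction is given in the frames $e_\pm$ by holomorphic maps $\sigma_\pm\colon\mathbf C^*\to G/\Pi$ with $\sigma_+=S\sigma_-$. For $|x|$ large it is given in the frame $e_0$ by $\sigma_0=n_+^{-1}\sigma_+$. As $y\to\pm\infty$ with $w$ fixed, $u$ converges to the $T$-fixed point in the $N_\pm$-orbit of $\sigma_\pm(w)$.

**Step 1.** *For $x$ large, $\sigma_0$ equals a $T$-fixed point $\sigma$.*

For any $T$-fixed point $\sigma$ we have $N_+\sigma\cap N_-\sigma=\{\sigma\}$. So if $\sigma_0(w)$ is not fixed, the two limits of $u$ differ. The fixed points are exactly the points of the orbit at which $u^\perp=0$. A path joining two of them satisfies $\int|\nabla_yu|\,|u^\perp|\,dy\ge c$. By (4.1), for $x$ large,
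$$\int_{\mathbf R}|d_{\mathbf A}u|^2\,dy\ge c$$
on every such line. If this occurs for one $w$, it occurs for all $w$ in a half-cylinder outside a discrete set. This contradicts $d_{\mathbf A}u\in L^2$.

**Step 2.** *We have $\sigma_\pm(w)\in N_\pm\sigma$ for every $w\in\mathbf C^*$.*

By Step 1 and analytic continuation this holds outside a discrete set. Suppose that it fails for $\sigma_+$ at $w_0$, and let $B$ be a small disc around $w_0$. Choose $y_\nu\to\infty$ with
$$\int_{\{y_\nu\}\times B}|\nabla_Au|^2\to0 .$$
The curvature on these discs tends to zero. So they carry unitary and holomorphic $T$-frames which differ by $1+o(1)$ in $C^1$. In the holomorphic frames, the reduction is a sequence of holomorphic maps $B\to G/\Pi$ with energy tending to zero.

By the mean value inequality for holomorphic curves, their oscillation near $w_0$ tends to zero. But $u(y_\nu,w_0)$ and $u(y_\nu,w)$ have different limits for $w\neq w_0$, a contradiction. The same argument applies to $\sigma_-$.

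**Step 3.** By Step 2, $\sigma_\pm=k_\pm\sigma$ for holomorphic maps $k_\pm\colon\mathbf C^*\to N_\pm$. Then $k_+^{-1}Sk_-$ fixes $\sigma$, contradicting Proposition 2.6(1). ∎

*Proof of Proposition 8.2.* Exhaust $\mathring Y$ by compact domains $\Omega_\nu$ with smooth boundary. The structure $D$ defines a holomorphic bundle over the Kähler manifold $S^1\times\Omega_\nu$. By [D2, Theorem 1], it has a unique Hermitian Yang–Mills metric with prescribed boundary values. This metric is $S^1$-invariant by uniqueness. It is a reduction to $K$, because the heat flow which constructs it preserves that property; compare [Si, Proposition 8.2].

We obtain $s_\nu$ with $\mathfrak m(e^{s_\nu/2}\mathbf A)=0$ and $s_\nu|_{\partial\Omega_\nu}=0$. Extend $s_\nu$ by zero. The section $\mathfrak m(\mathbf A)$ vanishes near the $p_j$ and decays exponentially. So Proposition A.1 and (8.1) give
$$\Lambda_\nu:=\sup|s_\nu|\le C+C\int_{\rho\le2R}|s_\nu|,\qquad \int\langle\Upsilon(\operatorname{ad}_{s_\nu})Ds_\nu,Ds_\nu\rangle\le C\Lambda_\nu . \tag{8.4}$$

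Suppose that $\Lambda_\nu\to\infty$ along a subsequence, and set $u_\nu=s_\nu/\Lambda_\nu$. We argue as in [Si, §5]. As $\Lambda\to\infty$, the function $\Lambda\Upsilon(\Lambda X)$ increases to $1/|X|$ for $X<0$, and to $\infty$ for $X\ge0$. So $Du_\nu$ is bounded in $L^2$. A subsequence converges almost everywhere, and weakly in $L^2_{1,\rm loc}$, to a section $u$ with $d_{\mathbf A}u\in L^2$. By the first part of (8.4), $u\ne0$.

By lower semicontinuity,
$$\int\langle\Theta(\operatorname{ad}_u)Du,Du\rangle\le C$$
for every continuous $\Theta\ge0$ with $\Theta(X)<1/|X|$ for $X<0$. Hence $Du$ lies in the negative eigenspaces of $\operatorname{ad}_u$. It follows that the invariant polynomials of $u$ are constant, and that the increasing eigenspace filtration of $\operatorname{ad}_u$ is weakly $D$-invariant.

By [UY], a weakly holomorphic $L^2_1$ subbundle over a complex surface is smooth outside a discrete set. Here that set is invariant under translation along the extra circle, so it is empty. This contradicts Proposition 8.3.

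Thus $\Lambda_\nu$ is bounded. We now use [BS, Proposition 1]. It states that, in a holomorphic frame, a Hermitian metric $H\in L^2_1$ with $H$, $H^{-1}$, and weak mean curvature bounded satisfies interior $C^{1,\alpha}$ estimates. Together with Schauder estimates, this gives a subsequence of $s_\nu$ converging in $C^\infty_{\rm loc}(\mathring Y)$. The limit satisfies $d_{\mathbf A}s\in L^2$ by (8.4). ∎

## 9. Asymptotic analysis

**Proposition 9.1.** *The section $s$ of Proposition 8.2 lies in $i\mathcal U$. Consequently $e^{s/2}\in\mathcal G^{\mathbf C}$, and both scattering maps are surjective.*

*Proof.* On the lift near $p_j$, the section $s$ is bounded and in $L^2_1$. It solves the equation weakly across the origin, which has zero capacity. By [BS, Proposition 1] it is smooth.

On the end, apply the same estimate on balls of radius $1/\log\rho$. This shows that every derivative of $s$ grows at most like a power of $\log\rho$.

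**Step 1.** *The section $s^\perp$ decays exponentially with all derivatives.*

Fix a regular Hermitian $\tau\in\mathfrak t$ and set
$$\psi=|e^{\operatorname{ad}_s/2}\tau|^2-|\tau|^2,\qquad \sigma=e^{-\operatorname{ad}_s}\tau .$$
We have $\psi=\langle(\cosh\operatorname{ad}_s-1)\tau,\tau\rangle$, and $s$ is bounded. So $\psi$, $|\sigma-\tau|^2$, and $|s^\perp|^2$ are comparable.

They are also comparable to $|\sigma^\perp|^2$. Indeed, $\sigma$ ranges in a compact subset of the orbit of $\tau$ on which $\langle\sigma,\tau\rangle\ge|\tau|^2$. This subset meets $\mathfrak t$ only at $\tau$, and the orbit is transverse to $\mathfrak t$ there.

Let $\mathbf B=e^{s/2}\mathbf A$ and $\tilde\tau=e^{\operatorname{ad}_s/2}\tau$. Then $D_{\mathbf B}\tilde\tau$ decays exponentially with all derivatives, and $\mathfrak d_{\mathbf B}\tilde\tau^*=e^{\operatorname{ad}_s/2}\mathfrak d_{\mathbf A}\sigma$. By (4.4),
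$$\Delta\psi=-2|d_{\mathbf B}\tilde\tau|^2+O(e^{-c\rho})\le-c|\mathfrak d_{\mathbf A}\sigma|^2+Ce^{-c\rho}. \tag{9.2}$$

For each root $\alpha$, the component $\sigma_\alpha$ satisfies
$$\operatorname{Re}\langle(\mathfrak d_{\mathbf A}\sigma)_\alpha,\sigma_\alpha\rangle=\tfrac12\partial_t|\sigma_\alpha|^2+\alpha(\Phi^{\mathfrak t})|\sigma_\alpha|^2+O(e^{-c\rho}). \tag{9.3}$$
Here $\alpha(\Phi^{\mathfrak t})$ has constant sign and modulus at least $c$.

Let $\kappa>0$ be small and $\rho_0$ large. Let $\phi$ be $1/\cosh(\kappa(\rho-\rho_0))$ times a fixed cut-off function supported on the end and equal to $1$ outside a compact set. Outside that set, $|d\phi|+|\Delta\phi|\le C\kappa\phi$. Integrating (9.3) and then (9.2) against $\phi$ yields
$$\int\phi\psi\le C\int\phi|\mathfrak d_{\mathbf A}\sigma|^2+Ce^{-\kappa\rho_0}\le C\kappa\int\phi\psi+Ce^{-\kappa\rho_0}.$$
For $\kappa$ small, this gives $\int\phi\psi\le Ce^{-\kappa\rho_0}$ for all large $\rho_0$. Interpolation with the derivative bounds proves the claim.

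**Step 2.** The $\mathfrak t$-component of the equation now reads $\Delta s^{\mathfrak t}=O(e^{-c\rho})$, with all derivatives. By Proposition A.2, $d_{\mathbf A}s\in\mathcal C^1_{3/2}$. Moreover, $\mathscr D_{\mathbf A}d_{\mathbf A}s$ decays exponentially. So $s\in i\mathcal U$.

By Propositions 5.2 and 5.4, the periodic monopole $\mathbf B$ has the same holomorphic data as $\mathbf A$. ∎

## 10. The hyperkähler structure

Both scattering maps are now known to be bijective. What remains rests on the following linear statement.

**Proposition 10.1.** *For every periodic monopole, $L_{\mathbf A}\colon\mathcal U\to\mathcal C^0_{5/2}$ is an isomorphism.*

*Proof.* If $u$ is bounded and $L_{\mathbf A}u=0$, then $|u|^2$ is subharmonic. By Proposition A.1, $d_{\mathbf A}u=0$. By Proposition 2.6(2), $u=0$.

Given $f\in\mathcal C^0_{5/2}$, solve $L_{\mathbf A}u_\nu=f$ on $\Omega_\nu$ with zero boundary values. Kato's inequality and Proposition A.1 give
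$$\sup|u_\nu|\le C+C\int_{\rho\le2R}|u_\nu| .$$
If $\sup|u_\nu|$ were unbounded, normalizing would produce a non-zero bounded element of the kernel. Hence there is a bounded solution $u$. It extends over the origin of each lift.

It remains to show that $d_{\mathbf A}u\in\mathcal C^1_{3/2}$. On the end, by Definition 4.2,
$$L_{\mathbf A_\infty}u=f'+B(a,d_{\mathbf A_\infty}u),\qquad f'\in\mathcal C^0_{5/2},$$
with $B$ bilinear and algebraic. The operator $L_{\mathbf A_\infty}$ equals $\Delta$ on $u^{\mathfrak t}$. By (4.1),
$$\Delta|u^\perp|+c|u^\perp|\le|L_{\mathbf A_\infty}u| .$$

Since $\Phi_\infty=O(\log\rho)$, local Schauder estimates lose at most a factor $\rho^\varepsilon$, and they lose nothing on $u^{\mathfrak t}$. They first give $d_{\mathbf A_\infty}u\in\mathcal C^1_{-\varepsilon}$. Three applications of Proposition A.2 then give, in turn,
$$d_{\mathbf A_\infty}u\in\mathcal C^1_{3/4-\varepsilon},\qquad \mathcal C^1_{5/4-\varepsilon},\qquad\mathcal C^1_{3/2}.\qquad∎$$

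*Proof of Theorem 5.5.* The set $\mathcal M$ is a disjoint union of quotients by $\mathcal G$ of the solution sets in affine spaces $\mathbf A+\mathcal A$.

**Step 1.** *The action of $\mathcal G$ is proper and has finite stabilizers at monopoles.*

Suppose that $\gamma_\nu(\mathbf A+a_\nu)=\mathbf A+b_\nu$, with $a_\nu$ and $b_\nu$ convergent in $\mathcal A$. Then
$$d_{\mathbf A}\gamma_\nu=\gamma_\nu a_\nu-b_\nu\gamma_\nu$$
is bounded in $\mathcal C^1_{3/2}$. By Arzelà–Ascoli and the proof of Proposition 4.3, a subsequence of $\gamma_\nu$ converges in $\mathcal C^1_0$. The displayed identity and the Leibniz rule then give convergence in $\mathcal G$. The stabilizers are compact, and their Lie algebra vanishes by Proposition 10.1.

**Step 2.** *The quotient is hyperkähler.*

Up to normalization,
$$\mathscr D_{\mathbf A}a=(d_{\mathbf A}^*a,\ d_{\mathbf A}^*Ia,\ d_{\mathbf A}^*Ja,\ d_{\mathbf A}^*IJa).$$
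At a monopole, $d_{\mathbf A}^*Id_{\mathbf A}=d_{\mathbf A}^*Jd_{\mathbf A}=d_{\mathbf A}^*IJd_{\mathbf A}=0$. By Proposition 10.1, $\mathscr D_{\mathbf A}$ is surjective and
$$\mathcal A=\ker\mathscr D_{\mathbf A}\oplus d_{\mathbf A}\mathcal U\oplus Id_{\mathbf A}\mathcal U\oplus Jd_{\mathbf A}\mathcal U\oplus IJd_{\mathbf A}\mathcal U. \tag{10.2}$$
This splitting is $L^2$-orthogonal, because the boundary term at radius $\rho$ is $O(\rho^{-1/2})$.

By Step 1 and the implicit function theorem, $\mathcal M$ is a Hausdorff orbifold with tangent space $\ker\mathscr D_{\mathbf A}$. Its dimension, which is finite, is determined in Step 4. The three constant Kähler forms on $\mathcal A$ descend to closed forms on $\mathcal M$. So the $L^2$ metric is hyperkähler, as in [HKLR].

**Step 3.** *The inverses of the scattering maps are holomorphic.*

We use the notation of the Dolbeault case; for the Betti case replace $I$ by $J$. Consider a chart $U$ around a point $0$, and the family $\mathbf A_u$ from Proposition 6.2. By Proposition 9.1 there is $\gamma_0\in\mathcal G^{\mathbf C}$ such that $\gamma_0\mathbf A_0$ is a monopole. The map
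$$U\times i\mathcal U\to i\mathcal C^0_{5/2},\qquad(u,s)\mapsto\mathfrak m(e^{s/2}\gamma_0\mathbf A_u)$$
is smooth, and its derivative in $s$ at $(0,0)$ is $L_{\gamma_0\mathbf A_0}$. So, after shrinking $U$, there is a smooth family of monopoles $\mathbf B_u=\gamma_u\mathbf A_u$. Its derivative is
$$\dot D_{\mathbf B}=\mathrm{Ad}_{\gamma}\dot D_{\mathbf A}-D_{\mathbf B}(\dot\gamma\gamma^{-1}).$$
The first term is complex linear in $\dot u$. The second lies in $d_{\mathbf B}\mathcal U\oplus Id_{\mathbf B}\mathcal U$. By (10.2), the induced map $U\to(\mathcal M,I)$ is holomorphic.

**Step 4.** *Conclusion.*

By Proposition 2.7 the charts have complex dimension $d$. By Proposition 7.1, small charts map to $\mathcal M$ with finite fibres. Every point of $\mathcal M$ lies in such an image, so $\dim_{\mathbf C}\mathcal M\ge d$ everywhere. Countably many charts suffice to cover $\mathcal M$, so Baire's theorem gives $\dim_{\mathbf C}\mathcal M\le d$.

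Each map $U\to\mathcal M$ is therefore open and locally finite, and it identifies precisely the isomorphic data. Since $\mathcal M$ is normal, a function on it is holomorphic if and only if its pullback to every chart is. Hence both scattering maps are biholomorphisms. Finally, $\mathcal M\neq\varnothing$ because $\mathcal M^{\rm Betti}\ne\varnothing$. ∎

## Appendix A. Scalar estimates

**Proposition A.1.** *Let $f\ge0$ be bounded and locally Lipschitz on $\mathring Y$. Suppose that, weakly,*
$$\Delta f\le B(1+\rho)^{-5/2}\Big(1+\sum_jr_j^{-1}\Big).$$
*Then $\sup f\le C\big(B+\int_{\rho\le2R}f\big)$. If $B=0$, then $f$ is constant.*

*Proof.* The inequality extends across the $p_j$, because $f$ is bounded. On $\{\rho\ge R\}$ the function $f+CB\rho^{-1/2}-\varepsilon\log\rho$ is subharmonic and tends to $-\infty$. Letting $\varepsilon\to0$ gives $\sup f\le\sup_{\rho\le R}f+CB$. The mean value inequality now gives the estimate. For $B=0$, apply the strong maximum principle. ∎

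**Proposition A.2.** *Let $f$ be a bounded function on the end.*

1. *If $f\ge0$ and $\Delta f+cf\le C\rho^{-\delta}$, then $f=O(\rho^{-\delta})$.*
2. *If $\Delta f=O(\rho^{-\delta})$ with $0<\delta<2$, then $df=O(\rho^{-\delta/2})$.*
3. *If $\Delta f=O(\rho^{-\delta})$ with $2<\delta<3$, then $df=O(\rho^{1-\delta})$.*

*Proof.* For (1), use the barrier $C'\rho^{-\delta}+\varepsilon\log\rho$. For (2), apply the interior gradient estimate on balls of radius $\rho^{\delta/2}/2$ in the universal cover of $Y$.

For (3), let $\bar f$ be the average of $f$ over $\theta$. The planar potential of $\Delta\bar f$, with kernel $\log|z-z'|-\log|z|$, is $O(\rho^{2-\delta})$. A bounded harmonic function on an exterior planar domain is a constant plus $O(\rho^{-1})$. Hence $\bar f=\text{const}+O(\rho^{2-\delta})$.

The $L^2$ norm of $f-\bar f$ over the circles satisfies the hypothesis of (1), so it is $O(\rho^{-\delta})$. Now apply the gradient estimate on balls of radius $\rho/2$. ∎
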